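\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{FRV}{Theorem (Firmo-Rib\'on-Velasco)}
\newtheorem*{LC}{Theorem (Le Calvez)}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\RR}{\mathbb R^2}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Conv}{\mathrm{Conv}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\BB}{\mathfrak B}
\newcommand{\EE}{\mathfrak E}

\begin{document}

\title[Nilpotent groups of homeomorphisms of the plane]{Fixed points for nilpotent groups\\ of homeomorphisms of the plane}
\author{Claude}
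\date{Autonomous unpublished manuscript}
\keywords{fixed point, nilpotent group, homeomorphism, invariant continuum, Nielsen class, braid}

\begin{abstract}
We prove that every nilpotent group of orientation-preserving homeomorphisms of the plane with a bounded orbit has a global fixed point. Neither differentiability, nor proximity to the identity, nor finite generation is required. We deduce the Cartwright-Littlewood theorem for nilpotent groups. If the generators differ from the identity by $1$-Lipschitz maps, there is a global fixed point in the closed convex hull of every bounded orbit, and the constant $1$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

By Brouwer's translation theorem \cite[1912]{Bro}, an orientation-preserving homeomorphism of the plane with a bounded orbit has a fixed point. Results of this kind for larger groups began with Lima \cite[1964]{Lim} and Plante \cite[1986]{Pla}, who treated connected abelian and nilpotent Lie groups acting on compact surfaces. For discrete groups, Bonatti \cite[1989]{Bon}, Handel \cite[1992]{Han} and Druck-Fang-Firmo \cite[2002]{DFF} found global fixed points for abelian or nilpotent groups of diffeomorphisms of the sphere whose generators are close to the identity.

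Franks-Handel-Parwani \cite[2007]{FHP} proved that a finitely generated abelian group of orientation-preserving $C^1$-diffeomorphisms of the plane with a bounded orbit has a global fixed point. Rib\'on \cite{Rib1} extended this to finitely generated nilpotent groups, and Firmo-Le Calvez-Rib\'on \cite[Theorem 1]{FLR} to all nilpotent groups. Smoothness provides a Thurston decomposition relative to an infinite set of fixed points, because a $C^1$-diffeomorphism is isotopically trivial near the accumulation points of that set. A homeomorphism, on the contrary, can braid its fixed points at every scale.

For homeomorphisms, global fixed points have been obtained under metric hypotheses. Mann \cite[2012]{Man} assumes a uniform bound on the orbits. The following theorem \cite[2013]{FRV} assumes a Lipschitz bound on the generators, and it also locates the fixed point. We write $\Fix(G)$ for the set of global fixed points of $G$, and $\Lip$, $\Conv$, $\Int$ for the Lipschitz constant, the convex hull and the interior.

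\begin{FRV}
Let $G$ be a $\sigma$-step nilpotent group generated by homeomorphisms $f$ of $\RR$ with $\Lip(f-Id)\le\delta_\sigma=\frac19\, 6^{-\sigma(\sigma+1)/2}$. If $\mathcal O$ is a bounded orbit of $G$, then $\Fix(G)$ meets $\overline{\mathcal O}\cup\Int(\Conv(\mathcal O))$.
\end{FRV}

Our main theorem says that the existence of the fixed point needs no regularity at all. As far as we know it is new even for two commuting homeomorphisms.

\begin{theo}\label{main}
Every nilpotent group of orientation-preserving homeomorphisms of $\RR$ with a bounded orbit has a global fixed point.
\end{theo}

The localization in the convex hull does need a hypothesis, and we determine the best constant.

\begin{theo}\label{hull}
Let $G$ be a nilpotent group generated by homeomorphisms $f$ of $\RR$ with $\Lip(f-Id)\le1$. If $\mathcal O$ is a bounded orbit of $G$, then $\Fix(G)$ meets $\overline{\mathcal O}\cup\Int(\Conv(\mathcal O))$.

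On the other hand, for every $L>1$ there is an orientation-preserving homeomorphism $f$ of $\RR$ with $\Lip(f-Id)\le L$ and with a periodic orbit whose convex hull contains no fixed point.
\end{theo}

A \emph{full continuum} is a non-empty compact connected subset of $\RR$ with connected complement. Cartwright and Littlewood \cite[1951]{CL} showed that an orientation-preserving homeomorphism has a fixed point in each invariant full continuum. This was extended to nilpotent groups in \cite{FRV} under the Lipschitz hypothesis above, and in \cite{Rib1} for $C^1$-diffeomorphisms.

\begin{theo}\label{cl}
A nilpotent group of orientation-preserving homeomorphisms of $\RR$ has a global fixed point in each invariant full continuum. In particular, every nilpotent group of orientation-preserving homeomorphisms of the closed disc has a global fixed point.
\end{theo}

It matters that the group acts on the whole plane: Boro\'nski \cite[2019]{Bor} gave a decreasing intersection of discs that carries two commuting homeomorphisms with no common fixed point.

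\section{Outline of the proof of Theorem \ref{main}}

Consider two commuting homeomorphisms $f$ and $g$, and suppose that $\Fix(f)$ and $\Fix(g)$ are compact, non-empty and disjoint. A theorem of Le Calvez gives fixed points of $g$ that are linked with $\Fix(f)$. We remove a minimal set $K$ of such points and lift the action to the universal covering of a component of $\RR-K$, in such a way that $f$ still has a non-empty compact fixed point set. Because of the linking, some fixed points of $f$ do not survive in the new plane. Since $K$ is far from $\Fix(f)$, nearby fixed points of $f$ survive or disappear together. So the operation cannot be repeated indefinitely, which is a contradiction.

The difficulty is to construct the lift when $K$ is a Cantor set on which $g$ is not isotopically trivial. In Section \ref{braids} we study the braids defined by $g$ on the finite subsets of $K$. If the pseudo-Anosov ones cannot be enlarged indefinitely, we obtain an invariant subsurface of finite type. If they can, we find an element $f^ag^b$ that moves the points of $K$ without braiding them, and this contradicts Le Calvez's theorem.

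Several ingredients come from the $C^1$ theory. The use of Nielsen classes and of lifts to universal coverings is due to \cite{FHP}, and our induction on the group is modelled on \cite{Rib1}. The passage from an invariant subsurface to a lift (Propositions \ref{finite} and \ref{lift}) follows \cite{FHP} and \cite[Section 3]{Rib2}. Lemma \ref{essential} is a variant of \cite[Proposition 5.3]{FHP} and \cite[Theorem 5]{FLR}. As in \cite{FRV}, localization is deduced from existence by an idea of Brown \cite{Br}. The main new points are Section \ref{braids} and the descent just described.

\section{Linked fixed points and lifts}

All actions are by orientation-preserving homeomorphisms, and they need not be faithful. A \emph{plane} is a surface homeomorphic to $\RR$. Minimal sets are compact and non-empty. If $U$ is a connected $G$-invariant open subset of a plane, a \emph{lift of $G$ over $U$} is an action of $G$ on the universal covering $\widetilde U$ for which the projection is equivariant. Note that $\widetilde U$ is a plane. The map of $\widetilde U$ given by $f\in G$ is written $\tilde f$.

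\begin{defn}
Let $K$ be a compact set invariant by $h$. A point $z\in\Fix(h)-K$ is \emph{$h$-linked with $K$} if no lift of $h$ to the universal covering of $\RR-\{z\}$ preserves a compact set that projects onto $K$.
\end{defn}

A point linked with an invariant compact subset of $K$ is linked with $K$, and an $h^n$-linked point is $h$-linked. Suppose that $K$ is $h$-minimal. Then $z$ is not linked as soon as some lift has a bounded orbit over $K$. In that case the covering has a continuous equivariant section over $K$, since a minimal set of the lift is disjoint from its translates. The main theorem of \cite{LeC} reads as follows.

\begin{LC}
If $O$ is a periodic orbit of period at least $2$ of an orientation-preserving homeomorphism $h$ of $\RR$, then the rotation number of $O$ around some fixed point $z$ is non-zero in $\R/\Z$. That is, $z$ is $h$-linked with $O$.
\end{LC}

\begin{lem}\label{linkset}
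Let $H$ be a finitely generated group preserving a compact set $K$. Let $L(H,K)$ be the set of points of $\Fix(H)-K$ that are $h$-linked with $K$ for some $h\in H$. Then $L(H,K)$ is bounded, and it is open and closed in $\Fix(H)-K$.
\end{lem}

\begin{proof}
Let $S$ be a finite symmetric generating set. Given $z_0\in\Fix(H)-K$, take closed discs $D\subset D'$ around $z_0$ that miss $K$, with $h^{-1}(D)\subset D'$ for $h\in S$. For $z\in\Fix(H)\cap\Int(D)$, the universal covering of $\RR-\{z\}$ restricts to that of $\RR-D$, and the lifts of $h\in S$ restrict to the lifts of $h:\RR-D'\to\RR-D$. So the action of the lifts of $H$ over $K$ does not depend on $z$.

Now take discs $K\subset D\subset D'$ with $h(D)\subset D'$ for $h\in S$. If $z\notin D'$, then $D'$ lifts homeomorphically, and every generator has a lift that preserves the resulting copy of $K$. Thus $z\notin L(H,K)$.
\end{proof}

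In the rest of this section $K$ is compact and totally disconnected, with at least two points, and $U=\RR-K$. Let $\Mod(K)$ be the group of orientation-preserving homeomorphisms that preserve $K$, modulo isotopy rel $K$. An isotopy rel $K$ matches the lifts to $\widetilde U$ of its two ends. The matching does not depend on the isotopy, since the free group $\pi_1(U)$ has trivial center.

A loop in $U$ is \emph{peripheral} if it is homotopic to a loop outside a disc containing $K$. A lift $\tilde f$ is \emph{peripheral} if it commutes with a non-trivial deck transformation represented by a peripheral loop. The \emph{Nielsen classes} of $f$ rel $K$ are the projections of the sets $\Fix(\tilde f)$. They are open and closed in $\Fix(f)\cap U$, and we apply to them the adjectives of the corresponding lifts.

\begin{lem}\label{nielsen}
Suppose that $f(K)=K$ and $\Fix(f)\cap K=\emptyset$.
\begin{itemize}
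\item[$(i)$] Let $K_0\subset K$ be compact and invariant. There is a property of lifts, ``$\tilde f$ is linked with $K_0$'', that is invariant under isotopy rel $K$ and is equivalent to $z$ being $f$-linked with $K_0$ whenever $\tilde f$ fixes a point over $z$. Peripheral lifts are not linked.
\item[$(ii)$] There are finitely many non-empty non-peripheral classes. They are compact, and their fixed point indices are invariant under isotopy rel $K$. If $\tilde f$ commutes with no non-trivial deck transformation, then $\Fix(\tilde f)$ is compact and projects injectively.
\item[$(iii)$] The centralizer of $f$ in $\Mod(K)$ permutes the non-peripheral classes of non-zero index. If $\gamma$ fixes the class of $z$, then $\gamma$ is isotopic rel $K$ to a homeomorphism that fixes $z$ and commutes with $f$ up to isotopy rel $K\cup\{z\}$.
\end{itemize}
\end{lem}

\begin{proof}
$(i)$ We measure angles in turns. Let $\theta(x,\tilde u)$ be a continuous determination of $\arg(u-x)$ on $K\times\widetilde U$. For $x\ne u$, let $\delta(x,u)$ be the variation of $\arg(f_t(u)-f_t(x))$ along an isotopy from $Id$ to $f$. The function
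\[ c(x)=\theta(f(x),\tilde f(\tilde u))-\theta(x,\tilde u)-\delta(x,u) \]
is continuous and integer valued. So it does not depend on $\tilde u$, and it does not change during an isotopy rel $K$. Call $\tilde f$ linked with $K_0$ if there is no $j\in\Z$ for which the sums $\sum_{i<n}(c\circ f^i-j)$ are uniformly bounded on $K_0$. Other choices of $\theta$ and $\delta$ change $c$ by a coboundary and a constant. Taking for $\tilde u$ a fixed point of $\tilde f$ gives the stated equivalence.

Suppose that $\tilde f$ is peripheral. Take discs with $K\subset D_0$ and $D_0\cup f(D_0)\subset D$. There is a component $V$ of the preimage of $\RR-D$ such that $\tilde f(\tilde u)\in V$ for all $\tilde u\in V$ with $\|u\|$ large. Choose $\theta$ so that it extends continuously to $D\times V$. The formula above then extends $c$ continuously to $D_0$, so $c$ is constant.

$(ii)$ If $z\in\Fix(f)$ is far away, then $f$ preserves the class in $\pi_1(U,z)$ of a large circle through $z$. So $z$ lies in a peripheral class. There are no fixed points near $K$. Both facts hold uniformly along an isotopy rel $K$, which gives the first two statements. Two points of $\Fix(\tilde f)$ with the same projection differ by a deck transformation that commutes with $\tilde f$, which gives the last one.

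$(iii)$ The first statement follows from $(ii)$. If $\gamma$ fixes the class of $z$, there is a lift $\tilde\gamma$ such that $\tilde\gamma\tilde f\tilde\gamma^{-1}$ is matched with $\tilde f$, where $\tilde f(\tilde z)=\tilde z$. After an isotopy of $\gamma$ rel $K$, we have $\tilde\gamma(\tilde z)=\tilde z$. The trajectory of $z$ under an isotopy rel $K$ from $Id$ to $[\gamma,f]$ is then null-homotopic in $U$, so the isotopy can be taken rel $z$.
\end{proof}

\begin{defn}
A \emph{disc system} for $K$ is a family of $m\ge2$ disjoint closed discs that meet $K$ and whose interiors cover $K$. A group \emph{preserves} it if every element permutes the discs up to isotopy rel $K$. A simple closed curve in $U$ is \emph{essential} if it surrounds at least two points of $K$, but not all of $K$.
\end{defn}

Curves are considered up to isotopy. If $K$ is finite, small discs around its points form a disc system that is preserved by $\Mod(K)$. If $K$ is an infinite minimal set of a nilpotent group, then it is a Cantor set. By amenability it carries an invariant probability measure $\mu$, which has full support and no atoms.

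\begin{lem}\label{system}
Let $K$ be a minimal Cantor set of a nilpotent group $G$. Suppose that $G$ preserves either a non-empty family of pairwise disjoint essential curves or, up to orientation, the free homotopy class of a non-peripheral loop. Then $G$ preserves a disc system.
\end{lem}

\begin{proof}
In the first case consider the orbit of one curve. The clopen subsets of $K$ surrounded by these curves are nested or disjoint, and they have the same measure. So they are equal or disjoint. Disjoint curves that surround the same set are isotopic. Hence the orbit is finite and, by minimality, it bounds a disc system. In the second case, the inner boundary curves of the subsurface filled by the loop form an invariant family as in the first case.
\end{proof}

\begin{pro}\label{finite}
Let $K$ be a minimal set of a nilpotent group $G$ that preserves a disc system. Then there is a lift of $G$ over $U$ with the following properties.
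\begin{itemize}
\item[$(i)$] For some $w\in G$, the set $\Fix(\tilde w)$ is non-empty and compact, and it projects injectively onto a class of non-zero index. Any $w$ for which $K$ is minimal will do.
\item[$(ii)$] For some $e\in G$, the lift $\tilde e$ is linked with $K$.
\end{itemize}
\end{pro}

\begin{proof}
Take a preserved system with the least number $m$ of discs. Collapsing the discs to a set $O$ of $m$ points gives a homomorphism $G\to\Mod(O)$, whose image is transitive on $O$. The image preserves no non-empty family of disjoint essential curves, since the outermost ones would bound a system with fewer discs. By \cite{Iva} the image is finite or virtually generated by a pseudo-Anosov class. By \cite[Lemma 2.1]{Rib1} it is realized by an isomorphic group $\Theta$ of periodic or pseudo-Anosov homeomorphisms $\theta_\gamma$ of $(\RR,O)$.

If $\Theta$ has torsion, its torsion subgroup is finite, normal and conjugate to a group of rotations. Let $p$ be its center, and let $\theta_e$ be a non-trivial rotation. If $\Theta$ has no torsion, it is generated by one element $\theta_e$, and we choose $p$ by applying Le Calvez's theorem to $\theta_e$ and $O$. In both cases $p\in\Fix(\Theta)-O$, and $p$ is $\theta_e$-linked with $O$.

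Identify the complement $W$ of the discs with $\RR-O$, and fix $\tilde p\in\widetilde U$ over $p$. Every $\gamma\in G$ is isotopic rel $K$ to a map $\gamma'$ that permutes the discs and equals $\theta_\gamma$ outside small neighborhoods of them. Let $\tilde\gamma$ be the lift matched with the lift of $\gamma'$ that fixes $\tilde p$. The maps $\gamma_1'\gamma_2'$ and $(\gamma_1\gamma_2)'$ act in the same way on $\pi_1(W,p)$. So the trajectory of $p$ in an isotopy between them commutes with this non-abelian subgroup of $\pi_1(U,p)$, and it is trivial. Thus $\gamma\mapsto\tilde\gamma$ is a lift of $G$. The $e'$-orbits in $K$ follow the $\theta_e$-orbits in $O$, so $p$ is $e'$-linked with $K$. This gives $(ii)$.

Let $w$ move every disc. This holds if $K$ is $w$-minimal. In general it holds if $w$ induces a non-trivial central element of the transitive nilpotent group of permutations of $O$. The lift of $w'$ that fixes $\tilde p$ preserves the component $\widetilde W$ of the preimage of $W$ that contains $\tilde p$, and it moves every component of $\widetilde U-\widetilde W$. A fixed point off $O$ of a non-trivial periodic or pseudo-Anosov map has non-zero index, and the corresponding lift has no other fixed point (cf. \cite{JG}). So $\tilde p$ is the only fixed point of the lift of $w'$. Therefore this lift, and also $\tilde w$, commutes with no non-trivial deck transformation. Now $(i)$ follows from Lemma \ref{nielsen}.
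\end{proof}

\begin{lem}\label{essential}
Suppose that $f(K)=K$ and $\Fix(f)\cap K=\emptyset$, and let $K_0\subset K$ be $f$-minimal. Then some Nielsen class of $f$ rel $K$ is linked with $K_0$ and has non-zero index.
\end{lem}

\begin{proof}
Take a small disc $D$ around a point $x\in K_0$, and let $f^n(x)$ be the first return of $x$ to $\Int(D)$. Let $f'=h\circ f$, where $h$ is supported in $D$ and sends $f^n(x)$ to $x$. Then $O=\{x,\dots,f^{n-1}(x)\}$ is a periodic orbit of $f'$ with $n\ge2$. Moreover $\Fix(f')=\Fix(f)$, and $f'=f$ near this set. Let $Y$ be the compact set of points that are $f$-linked with $K_0$. If $D$ is small enough, two more properties hold.

First, no $z\in\Fix(f)-Y$ is $f'$-linked with $O$. Indeed, there is a continuous equivariant section over $K_0$ for each such $z$, and by the proof of Lemma \ref{linkset} finitely many sections serve for all $z$. Each of them maps $K_0\cap D$ into one lift of $D$, so $O$ lifts to a periodic orbit.

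Second, each class of $f$ rel $K$ contained in $Y$ lies in one class of $f'$ rel $O$. Indeed, by compactness, the paths and homotopies that witness these equivalences can be taken in a fixed compact subset of $U$, and we can make $D\cup f^{-1}(D)$ miss it.

Proposition \ref{finite}, applied to $\langle f'\rangle$ and $O$, gives a class of $f'$ rel $O$ that is linked with $O$ and has non-zero index. It is contained in $Y$, and it is a finite union of classes of $f$ rel $K$. One of these has non-zero index.
\end{proof}

\section{Braids on a minimal set of fixed points}\label{braids}

In this section $K$ is a minimal Cantor set of a nilpotent group $G$, with invariant probability measure $\mu$. We are given $g\in G$ that fixes $K$ pointwise, and whose class in $\Mod(K)$ is non-trivial and central in the image of $G$. The next result replaces the $C^1$ hypothesis.

\begin{pro}\label{reduction}
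Suppose that either $K$ is minimal for some $f\in G$, or $g$ is a commutator of two elements of $G$. Then $G$ preserves a disc system.
\end{pro}

We can cover $K$ by the interiors of finitely many disjoint closed discs of arbitrarily small diameter. If $F\subset K$ has exactly one point in each disc, the complement of the discs includes in $\RR-F$ as a homotopy equivalence. So two curves that are isotopic, or disjoint, relative to all large finite subsets of $K$ have the same property rel $K$. A class that fixes every curve is trivial \cite{HMV}. Hence the class $g_F$ of $g$ in $\Mod(F)$ is non-trivial for some finite $F\subset K$.

We use the Nielsen-Thurston theory of pure mapping classes of the sphere \cite{Iva}. For a finite set $F\subset\Fix(g)$, the class $g_F$ fixes each curve of its canonical reduction system $\sigma(F)$, and it is trivial or pseudo-Anosov on each complementary piece. The \emph{holes} of a piece are its complementary discs and its punctures. The hole that contains $\infty$ is the \emph{unbounded} one. Since the pieces form a tree, any three points of $F\cup\{\infty\}$ lie in distinct holes of exactly one piece.

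We call $F$ \emph{pseudo-Anosov} if $g_F$ is. Then $F$ has at least three points. This property is open among $k$-tuples of distinct points of $K$, and it is $G$-invariant. If $A\subset F$ is pseudo-Anosov, no curve of $\sigma(F)$ is essential rel $A$. So there is one piece $\Sigma(A,F)$ that has the points of $A\cup\{\infty\}$ in distinct holes, and it is pseudo-Anosov. Conversely, choosing a point of $F$ in each bounded hole of a pseudo-Anosov piece gives a pseudo-Anosov set.

\begin{lem}\label{separated}
Let $K'\subset\Fix(g)$ be compact. Given $k$ and $\delta>0$, there is $\epsilon>0$ such that every pseudo-Anosov subset of $K'$ with $k$ points and diameter at least $\delta$ is $\epsilon$-separated.
\end{lem}

\begin{proof}
Choose $\delta/3=r_0>r_1>\dots>r_k=\epsilon$ so that, for all $x\in K'$, the map $g$ sends the closed ball $B[x,r_{j+1}]$ into the open ball $B(x,r_j)$. Suppose that the set has two points $x,y$ at distance less than $\epsilon$. One of the annuli $r_{j+1}\le\|u-x\|<r_j$ misses the set. Then $B[x,r_{j+1}]$ and its image are discs in $B(x,r_j)$ that contain all the points of the set lying in that ball. So their boundaries are isotopic. This is an invariant essential curve, which is impossible.
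\end{proof}

\begin{lem}\label{tame}
If $K$ has no pseudo-Anosov subset, or has a maximal one, then $G$ preserves a disc system.
\end{lem}

\begin{proof}
Call an essential curve of $\RR-K$ \emph{canonical} if it belongs to $\sigma(F)$ for all large finite $F\subset K$. Canonical curves are pairwise disjoint and $G$ permutes them. By Lemma \ref{system} it suffices to find one.

In the first case every $g_F$ is a multitwist, and we fix a finite set $A$ and a curve $c_0\in\sigma(A)$. In the second case let $A$ be a maximal pseudo-Anosov set. Then, for all $F\supset A$, each bounded hole of $\Sigma(A,F)$ contains exactly one point of $A$. Put $k=\sharp A$.

We need the following consequence of \cite[Proposition 4.6]{MM1} and \cite[Section 2]{MM2}. There is $M=M(k)$ with this property. Let $Y$ be a pseudo-Anosov piece of $g_F$ with $k+1$ holes or, if $g_F$ is a multitwist, an annulus around a curve of $\sigma(F)$. If a curve $c$ cuts $Y$, that is, cannot be isotoped off $Y$, then no curve disjoint from both $c$ and $g^M(c)$ cuts $Y$. Indeed, the projections of $c$ and $g^M(c)$ to the curve complex of $Y$ are at a distance that grows linearly with $M$, uniformly, while disjoint curves that cut $Y$ have projections at a uniformly bounded distance.

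Take a disc system $D_1,\dots,D_r$ so fine that each $D_i\cup g^M(D_i)$ lies in the interior of a disc $D_i^+$ containing at most one point of $A$. Let $W$ be the complement of the $D_i$. Extend $A$ to a set $F_0$ with exactly one point in each $D_i$. Let $F\supset F_0$ have at least two points in each $D_i$.

In the first case, fix $c_1\in\sigma(F_0)$ that becomes $c_0$ when the points outside $A$ are forgotten. Let $Y_F$ be an annulus around a curve of $\sigma(F)$ that becomes $c_1$ rel $F_0$. In the second case let $Y_F=\Sigma(A,F)$, which becomes $\Sigma(A,F_0)$ rel $F_0$. In both cases $Y_F$ surrounds at least two points of $A$, so it cannot be isotoped into $D_i^+$.

If $\partial D_i$ cut $Y_F$, then $\partial D_i^+$ would not cut it, and $Y_F$ could be isotoped into $D_i^+$. Hence no $\partial D_i$ cuts $Y_F$, and we can isotope $Y_F$ into $W$. Its isotopy class in $W$ is determined by its class rel $F_0$, so it does not depend on $F$. An inner boundary curve of this subsurface of $W$ is canonical.
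\end{proof}

Let $P_k$ be the pure braid group, and let $\Delta^2$ be the full twist. The centralizer $Z(\varphi)$ in $P_k$ of a pseudo-Anosov braid $\varphi$ is isomorphic to $\Z^2$, and $\langle\varphi,\Delta^2\rangle$ has finite index in it \cite[Proposition 4.1]{GW}.

We equip each homeomorphism with an isotopy from the identity. Up to homotopy, this is unique except for adding full turns. Let $\mathfrak X$ be a compact set of $k$-tuples of distinct points of $K$. Since $\mathfrak X$ is totally disconnected, it has a \emph{trivialization}: a continuous choice of homotopy classes of paths from a base tuple to the tuples of $\mathfrak X$. If $\gamma(\mathfrak X)=\mathfrak X$, these paths close up the trajectory of $X\in\mathfrak X$ to a braid $\beta(\gamma,X)\in P_k$. This is a cocycle, locally constant in $X$.

A \emph{box} is a product of pairwise disjoint non-empty clopen subsets of $K$, at least two in number, each invariant under a finite index subgroup of $G$. If $\gamma$ preserves some box, then for every $\mathfrak X$ as above
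\begin{equation}\label{conj}
\beta(g,\gamma X)=\beta(\gamma,X)\,\beta(g,X)\,\beta(\gamma,X)^{-1}.
\end{equation}
Indeed, $\gamma$ and $g$ commute up to isotopy rel $K$, so \eqref{conj} holds up to a factor $\Delta^{2j}$ that is the same for all tuples. The linking number under $g$ of the first two entries is bounded on the box, and it changes by $j$ when we apply $\gamma$. So $j=0$.

Every box containing $X$ has a sub-box containing $X$ on which the conjugacy class of $\beta(g,\cdot)$ is constant. To see this, declare two points of a factor equivalent if exchanging them never changes that conjugacy class. There are finitely many equivalence classes, they are clopen, and by \eqref{conj} the stabilizer of the box permutes them. We can then trivialize the sub-box so that $\beta(g,\cdot)$ is a constant $\varphi$. By \eqref{conj}, the cocycle of its stabilizer takes values in the centralizer of $\varphi$.

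Let $\mathcal R_\epsilon$ be the equivalence relation on $K$ generated by the pairs $(\gamma x,\gamma y)$ with $\gamma\in G$ and $\|x-y\|<\epsilon$. It has finitely many classes. They are clopen, and $G$ permutes them transitively.

\begin{lem}\label{box}
The entries of a pseudo-Anosov tuple $A=(a_1,\dots,a_k)$ lie in distinct classes of $\mathcal R_\epsilon$ if $\epsilon$ is small. In particular $A$ belongs to a box of pseudo-Anosov tuples on which $\beta(g,\cdot)$ is constant.
\end{lem}

\begin{proof}
The set $E$ of points $x\in K$ such that $(x,a_2,\dots,a_k)$ is a pseudo-Anosov tuple is a neighborhood of $a_1$ in $K$. Since $\mu(\gamma E)=\mu(E)>0$, the diameters of the sets $\gamma E$ are bounded below. So for each $\gamma\in G$ there is $x\in E$ with $\gamma x$ at a definite distance from $\gamma a_2$. By Lemma \ref{separated}, $\|\gamma a_2-\gamma a_3\|$ is bounded below independently of $\gamma$. By the same lemma, all the tuples $\gamma(x,a_2,\dots,a_k)$ with $x\in E$ and $\gamma\in G$ are uniformly separated.

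By compactness there is $\epsilon>0$ such that these tuples remain pseudo-Anosov when one entry is moved in $K$ by less than $\epsilon$. Hence $E$ is a union of classes of $\mathcal R_\epsilon$. It contains $a_1$ and no other $a_i$. The same argument applies to each entry.
\end{proof}

\begin{lem}\label{maximal}
If $K$ is minimal for some $f\in G$, then $K$ has no pseudo-Anosov subset or has a maximal one.
\end{lem}

\begin{proof}
Otherwise there is a pseudo-Anosov tuple $A=(a_1,\dots,a_k)$, and it is contained in arbitrarily large pseudo-Anosov sets. Let $\BB=C_1\times\dots\times C_k$ be a box containing $A$ on which $\beta(g,\cdot)\equiv\varphi$. We write $Z(\varphi)$ additively.

\smallskip
\emph{Step 1. There is $v=f^ag^b$, with $a\ge1$, that preserves $\BB$ and has an isotopy for which the braids $\beta(v^n,A)$, $n\in\Z$, form a finite set.}

By Lemma \ref{box} the number of classes of $\mathcal R_\epsilon$ is unbounded as $\epsilon\to0$, so their measure tends to $0$. Hence there is $A'\in\BB$, arbitrarily close to $A$, such that the $2k$ entries of $(A,A')$ lie in distinct classes for some $\epsilon$. Take a box $\EE\times\EE'\subset\BB\times\BB$ containing $(A,A')$ on which the braid of $g$ is a constant $\psi\in P_{2k}$.

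As in Lemma \ref{separated}, $\psi$ preserves a small circle around each pair $\{a_i,a_i'\}$. Outside these circles it is the pseudo-Anosov braid $\varphi$. So the centralizer of $\psi$ preserves each circle. Therefore the two maps $P_{2k}\to P_k$ that forget $A$ or $A'$ coincide on this centralizer.

Let $f_1$ be a positive power of $f$ that preserves $\BB$, $\EE$ and $\EE'$, and let $t=\beta(f_1,\cdot):\BB\to Z(\varphi)$. Apply the two forgetful maps to the cocycle of $f_1$ on $\EE\times\EE'$. We obtain $t(X)$ and $t(X')$, up to changes of trivialization. These changes commute with $\varphi$, since all the trivializations involved give $g$ the braid $\varphi$. So there is a locally constant map $u:\EE\times\EE'\to Z(\varphi)$ with
\begin{equation}\label{cob}
t(X)-t(X')=u(f_1X,f_1X')-u(X,X').
\end{equation}

Declare $X_1,X_2\in\EE$ equivalent if $u(X_1,\cdot)-u(X_2,\cdot)$ is constant. There are finitely many classes, and $f_1$ permutes them by \eqref{cob}. Replace $f_1$ by a power that preserves the class $E$ of $A$; then \eqref{cob} remains valid. On $E\times\EE'$ we have $u(X,X')=u_1(X)+u_2(X')$, and the variables in \eqref{cob} separate. Thus $t-u_1\circ f_1+u_1$ is a constant $\tau\in Z(\varphi)$ on $E$, and $\beta(f_1^n,A)-n\tau$ takes finitely many values. There are integers $s\ge1$, $b$ and $j$ with $s\tau+b\varphi+j\Delta^2=0$. We take $v=f_1^sg^b$, and add $j$ full turns to its isotopy.

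\smallskip
\emph{Step 2. Choice of a linked point.}

The map $v$ acts on $K$ as $f^a$. So it has no fixed points in $K$, and $K$ is the union of at most $a$ minimal sets of $v$. Take a pseudo-Anosov set $B\supset A$ with more than $a$ points. Two distinct points $y,y'\in B$ lie in the same $v$-minimal set $K_0$.

By Lemma \ref{essential} there is $z\in\Fix(v)$ that is $v$-linked with $K_0$ and whose class rel $K$ has non-zero index. By Lemma \ref{nielsen}, a positive power of $g$ is isotopic rel $K$ to a map that fixes $z$ and commutes with $v$ up to isotopy rel $K\cup\{z\}$. This map has the same pseudo-Anosov subsets in $K$ as $g$, and from now on we call it $g$. Now \eqref{conj} holds for powers of $v$ and tuples in $K\cup\{z\}$. We will contradict the choice of $z$ by finding a bounded orbit over $K_0$ in the universal covering of $\RR-\{z\}$.

Let $F$ be a tuple in $K\cup\{z\}$ whose $v$-orbit is relatively compact in the space of tuples of distinct points. Then $\beta(g,v^nF)$ takes finitely many values. By \eqref{conj},
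\begin{equation}\label{cosets}
\text{the $\beta(v^n,F)$ lie in finitely many cosets of the centralizer of $\beta(g,F)$.}
\end{equation}

Suppose that $F\subset K\cup\{z\}$ is pseudo-Anosov and contains $A$. Its orbit is relatively compact by Lemma \ref{separated}, since $v$ preserves $C_1$ and $C_2$. Forgetting the points outside $A$ is injective on the centralizer in \eqref{cosets}, because that group is $\Z^2$ and its image has rank two. By Step 1 the braids $\beta(v^n,F)$ form a finite set. Let $\ell_n(x,x')$ be the winding number of a pair of points during the isotopy of $v^n$. We conclude that
\begin{equation}\label{bounded}
\ell_n(x,x')\ \text{is bounded in $n$, for all distinct } x,x'\in F.
\end{equation}

For a finite set $F\subset K$ that contains a tuple $X$ of $\BB$, put $\Sigma_F=\Sigma(X,F\cup\{z\})$. This piece does not depend on $X$. Indeed, we can pass from one tuple to another by changing one entry at a time, and a piece is determined by $\infty$ and two points. For the same reason, the points of $B$ lie in distinct holes of $\Sigma_F$ if $B\subset F$.

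\smallskip
\emph{Step 3. The case where $z$ lies in a bounded hole of $\Sigma_F$ for some $F\supset B$.}

If that hole misses $B$, then $B\cup\{z\}$ is contained in a pseudo-Anosov set, and $\ell_n(y,z)$ is bounded by \eqref{bounded}. Otherwise the hole contains one point $x\in B$, and we may suppose $x\ne y$. Then $\sigma(B\cup\{z\})$ consists of a curve around $x$ and $z$. In a pure braid that preserves this curve, the strand $y$ has the same linking number with $x$ and with $z$. The orbit of $B\cup\{z\}$ is relatively compact, since that of $B$ is and $z\notin K$. By \eqref{cosets}, $\ell_n(y,z)-\ell_n(y,x)$ is bounded. So is $\ell_n(y,x)$, by \eqref{bounded}.

In both situations $\ell_n(y,z)$ is bounded. Hence a lift of $v$ has a bounded orbit over $y$, a contradiction.

\smallskip
\emph{Step 4. The case where $z$ lies in the unbounded hole of $\Sigma_F$ for all $F\supset B$.}

Let $D_F$ be the union of $\Sigma_F$ and its bounded holes. For $F\supset B$ it is a disc that misses $z$. Suppose that $F\subset F'$, that $F$ contains a tuple of $\BB$, and that $z\notin D_{F'}$. Then $\partial D_{F'}$ is $g$-invariant rel $F\cup\{z\}$, so it does not cut $\Sigma_F$, and it surrounds that tuple. Hence $D_F\subset D_{F'}$ up to isotopy rel $F\cup\{z\}$. Thus all the $D_F$ are discs that miss $z$, and they are nested in this sense. Moreover $v(D_F)$ is isotopic to $D_{v(F)}$.

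Let $K^-$ be the union of the sets $F\cap D_F$. It is $v$-invariant, and it contains $B$ and $C_1$. Lifting the discs $D_F$ coherently to the universal covering of $\RR-\{z\}$ gives a section $s$ over $K^-$ such that each $s(F\cap D_F)$ lies in one lift of $D_F$. This property determines $s$ up to a deck transformation. So some lift $\hat v$ satisfies $\hat v\circ s=s\circ v$.

The disc $D_F$ can be kept unchanged when the points of $F$ are moved slightly in $K$. So if $F$ ranges over a compact set of pseudo-Anosov tuples, each containing a tuple of $\BB$, the angular coordinates of the points of $s(F)$ differ by a bounded amount. Applying this to the tuples $(x,a_2,\dots,a_k)$ with $x\in C_1$, we see that $s(C_1)$ is bounded. Applying it to the closure of the orbit of $B$, we see that $s(v^ny)$ stays at a bounded distance from $s(v^na_1)\in s(C_1)$. Hence $s(y)$ has a bounded $\hat v$-orbit, again a contradiction.
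\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
The first case follows from Lemmas \ref{tame} and \ref{maximal}. Let $g=[\gamma_1,\gamma_2]$. By Lemma \ref{tame} it suffices to show that there is no pseudo-Anosov tuple. Otherwise, take a box on which $\beta(g,\cdot)$ is a constant pseudo-Anosov braid $\varphi$, and let $G_0$ be its stabilizer. Compose $\beta$ with a homomorphism $Z(\varphi)\to\Z$ that kills $\Delta^2$ but not $\varphi$, and integrate over the box with respect to the product measure $\mu^k$. We get a homomorphism $G_0\to\R$ that depends only on classes in $\Mod(K)$ and does not vanish at $g$. Choose $r\ge1$ with $\gamma_1^r,\gamma_2^r\in G_0$. Since the class of $g$ is central, $g^{r^2}=[\gamma_1^r,\gamma_2^r]$ in $\Mod(K)$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main} for finitely generated groups}\label{fg}

\begin{remark}\label{collapse}
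Let $K$ be a minimal set, and let $\widehat K$ be the complement of the unbounded component $U$ of $\RR-K$. If $\widehat K$ is connected, it is an invariant full continuum. Otherwise, by Moore's theorem \cite{Moo}, collapsing each component of $\widehat K$ to a point gives a new plane. The action descends to it. The image $K^*$ of $K$ is a totally disconnected minimal set with at least two points, and its complement is $U$. A point of $U$ that is linked with $K^*$ is linked with $K$.
\end{remark}

\begin{pro}\label{lift}
Let $G=\langle N,f\rangle$ be nilpotent, with $N$ normal. Let $K\subset\Fix(N)$ be an $f$-minimal set that is not a point. Then there is a lift of $G$ over a component of $\RR-K$ such that$\,:$
\begin{itemize}
\item[$(i)$] $\Fix(\tilde f)$ is non-empty and compact, and it projects injectively$\,;$
\item[$(ii)$] for some $e\in G$, every fixed point of $\tilde e$ projects to a point that is $e$-linked with $K$.
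\end{itemize}
\end{pro}

\begin{proof}
Suppose that $\widehat K$ is connected. By minimality $K=\partial\widehat K$, so $K$ is connected. By the Cartwright-Littlewood theorem, $f$ has a fixed point in a bounded component $U$ of $\RR-K$, and $U$ is simply connected. An orientation-preserving homeomorphism preserves each component of the complement of its fixed point set \cite{BK}. So every element of $N$ preserves $U$: either it has a fixed point in $U$, or $U$ is such a component. The action on $U$ satisfies $(i)$. It satisfies $(ii)$ with $e=f$, because $\arg(x-z)$ has no continuous determination on $K$ when $z\in U$.

By Remark \ref{collapse} we may now suppose that $K$ is totally disconnected. If $G$ preserves a disc system, we apply Proposition \ref{finite}. Suppose that it does not. Then $K$ is a Cantor set, so no non-zero power of $f$ is in $N$, and $G=N\rtimes\langle f\rangle$. The image of $N$ in $\Mod(K)$ is trivial. Otherwise it would contain a non-trivial central element of the image of $G$, contradicting Proposition \ref{reduction}.

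Lemma \ref{essential} gives a lift $\tilde f$ that has fixed points and is linked with $K$. It is not peripheral. If it commuted with a non-trivial deck transformation, then $G$ would preserve the class of a non-peripheral loop, contradicting Lemma \ref{system}. So $(i)$ holds by Lemma \ref{nielsen}, and $(ii)$ holds with $e=f$. Finally, each element of $N$ has a unique lift that commutes with all deck transformations. These lifts form a group normalized by $\tilde f$, and together with $\tilde f$ they define a lift of $G$.
\end{proof}

Say that a group has \emph{property} (B) if each of its actions on a plane with a non-empty compact invariant set has a global fixed point. Cyclic groups have property (B) by Brouwer's theorem. The next observation is as in \cite{Rib1}.

\begin{lem}\label{subnormal}
Let $H$ be a nilpotent group whose finitely generated subgroups have property $\mathrm{(B)}$. If $H$ acts on a plane and $\Fix(w)$ is non-empty and compact for some $w\in H$, then so is $\Fix(H)$.
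\end{lem}

\begin{proof}
By the finite intersection property we may suppose that $H$ is finitely generated. Then all its subgroups are finitely generated, and there is a chain $\langle w\rangle=H_0\lhd H_1\lhd\dots\lhd H_r=H$. If $\Fix(H_i)$ is non-empty and compact, then $H_{i+1}$ preserves it and so has a fixed point.
\end{proof}

\begin{theo}\label{fgtheo}
Every finitely generated nilpotent group has property $\mathrm{(B)}$.
\end{theo}

\begin{proof}
Let $G$ be non-cyclic, of nilpotency class $c$. Let $Z$ be the $(c-1)$-st term of its upper central series, and let $d$ be the least number of generators of the abelian group $G/Z$. Then $d\ge2$. We argue by induction on $(c,d)$ in the lexicographic order.

Call a subgroup \emph{thin} if its image in $G/Z$ can be generated by $d-1$ elements. Subgroups of thin subgroups are thin. A thin subgroup has smaller class, or the same class and a smaller $d$, so it has property (B). Suppose that $G$ acts on a plane with a non-empty compact invariant set and with no global fixed point.

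\smallskip
\emph{Step 1. Let $H=\langle N,f\rangle$ be thin, with $N$ and $H$ normal in $G$. For any action of $G$ on a plane, let $K\subset\Fix(N)$ be a non-empty compact $G$-invariant set that misses $\Fix(H)$. Then $L(H,K)$ is non-empty, compact and $G$-invariant.}

It is compact by Lemma \ref{linkset}, and it is invariant because $H$ is normal. Apply Proposition \ref{lift} to $H$ and an $f$-minimal subset of $K$. The lift of $H$ has a global fixed point by Lemma \ref{subnormal}, and this point projects into $L(H,K)$.

\smallskip
\emph{Step 2. There is an action of $G$ on a plane $\Pi_0$, with no global fixed point, in which some $w\in G$ has a non-empty compact fixed point set.}

Take a thin subgroup $M\supset Z$ with $G/M$ cyclic. There is a chain $1=N_0\subset\dots\subset N_s=M$ of normal subgroups of $G$ with cyclic quotients. If $\Fix(N_i)$ contains a non-empty compact invariant set $K$, so does $\Fix(N_{i+1})$: take $K\cap\Fix(N_{i+1})$ or, if this is empty, $L(N_{i+1},K)$. Hence $\Fix(M)$ contains a minimal set of $G$, which is not a point. Proposition \ref{lift} gives the required action.

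\smallskip
\emph{Step 3. The descent.}

Every element of $\Z^d$ is a multiple of a member of a basis. So we can choose generators $h_1,\dots,h_d$ of $G$ modulo $Z$ with $w\in\langle Z,h_1\rangle$. Consider the thin normal subgroups
\[ H_1=\langle Z,h_1,\dots,h_{d-1}\rangle,\qquad H_2=\langle Z,h_2,\dots,h_d\rangle . \]
We construct actions of $G$ on planes $\Pi_n$, with no global fixed point, such that the set $R_n$ of fixed points of $H_1$ in $\Pi_n$ is non-empty and compact. For $n=0$ this holds by Lemma \ref{subnormal}.

Given $\Pi_n$, the set $R_n$ is $G$-invariant and misses $\Fix(H_2)$. By Step 1, applied with $N=\langle Z,h_2,\dots,h_{d-1}\rangle$ and $f=h_d$, there is a minimal set $K_n\subset L(H_2,R_n)$ of $G$. It is $h_1$-minimal and it is not a point. Let $\Pi_{n+1}$ be the lift given by Proposition \ref{lift} for $G=\langle H_2,h_1\rangle$ and $K_n$. By Lemma \ref{subnormal} the set $R_{n+1}$ is non-empty and compact, and it projects injectively into $R_n$.

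This projection is not onto $R_n$. Indeed, let $y\in K_n$. The map $\Pi_{n+1}\to\Pi_n-\{y\}$ lifts to the universal covering of $\Pi_n-\{y\}$, and the lifted map semi-conjugates each $h\in H_2$ to a lift of $h$. That lift preserves the image of $R_{n+1}$, which is compact. If this image projected onto $R_n$, then $y$ would not belong to $L(H_2,R_n)$.

Let $\pi_n:\Pi_n\to\Pi_0$ be the composite projection. We have shown that the sets $\pi_n(R_n)\subset R_0$ are strictly decreasing. Cover $R_0$ by finitely many open discs $D$ with the following property: there is an open disc $D'\supset D$ that misses $\Fix(H_2)$ and contains $h(D)$ for every $h$ in a fixed finite generating set of $H_1$.

All the removed sets $K_n$ lie over $\Fix(H_2)$. So, by induction, $\pi_n$ maps each component of $\pi_n^{-1}(D')$ homeomorphically onto $D'$. Suppose that a point of $R_n$ lies over $D$, and let $\widetilde D\subset\widetilde D'$ be the lifts that contain it. Then every generator of $H_1$ maps $\widetilde D$ into $\widetilde D'$. Hence every point of $R_0\cap D$ lifts to a point of $R_n$. Therefore $\pi_n(R_n)$ is a union of some of the finitely many sets $R_0\cap D$. This is incompatible with strict decrease.
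\end{proof}

\section{The Cartwright-Littlewood theorem and the general case}

\begin{proof}[Proof of Theorem \ref{cl}]
Let $\mathcal C$ be a full continuum invariant by the nilpotent group $G$. By the finite intersection property we may suppose that $G$ is finitely generated. Suppose that $\mathcal C$ misses $\Fix(G)$, and let $U$ be the component of $\RR-\Fix(G)$ that contains it. Some disc in $U$ contains $\mathcal C$, so $\mathcal C$ lifts homeomorphically to a continuum $\widetilde{\mathcal C}\subset\widetilde U$. Every element of $G$ has a unique lift that preserves $\widetilde{\mathcal C}$. This is a lift of $G$ with no global fixed point, contradicting Theorem \ref{fgtheo}. An action on the closed disc extends radially to the plane, which gives the last statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be a minimal set of $G$ that is not a point. By Theorem \ref{cl} and Remark \ref{collapse} we may suppose that $K$ is totally disconnected. By Theorem \ref{fgtheo}, Lemma \ref{subnormal} applies to all nilpotent groups. Together with Proposition \ref{finite}, it shows that a nilpotent group has a global fixed point if it preserves a disc system for one of its minimal sets. In particular a finite orbit is enough. So it suffices to find a fixed point of a finite index subgroup, and we may suppose that $K$ is a Cantor set for which $G$ preserves no disc system.

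There is $h\in G$ that acts non-trivially on $K$ and whose class is central in the image of $G$ in $\Mod(K)$. This is clear if the image is abelian. Otherwise take a commutator $h$ whose class is central and non-trivial. It does not fix $K$ pointwise, by Proposition \ref{reduction}. The set $\Fix(h)\cap K$ is $G$-invariant, so it is empty.

Let $K_0\subset K$ be $h$-minimal. By Lemma \ref{essential} there is a point $z$, $h$-linked with $K_0$, whose class has non-zero index. By Lemma \ref{nielsen} the stabilizer $G_1$ of this class has finite index, and it contains $h$. Each $\gamma\in G_1$ is isotopic rel $K$ to a map that fixes $z$ and commutes with $h$ up to isotopy rel $K\cup\{z\}$. In particular $z$ is $h$-linked with $\gamma(K_0)$.

The set $K$ is a finite disjoint union of minimal Cantor sets of $G_1$. Let $K_1$ be the one that contains $K_0$. Let $\tilde h$ be a lift of $h$ to the universal covering of $\RR-K_1$ that fixes a point over $z$. It is linked with every $\gamma(K_0)$, $\gamma\in G_1$, so it is not peripheral. Consider the lifts $\tilde\gamma$ of elements of $G_1$ such that $\tilde\gamma\tilde h\tilde\gamma^{-1}$ is matched with $\tilde h$. They form a group that maps onto $G_1$. The kernel $\Gamma$ is the free group of deck transformations that commute with $\tilde h$. There are three cases.

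If $\Gamma$ is trivial, we have a lift of $G_1$ in which $\Fix(\tilde h)$ is non-empty and compact. So $G_1$ has a fixed point by Lemma \ref{subnormal}.

If $\Gamma\cong\Z$, then $G_1$ preserves, up to orientation, the class of a non-peripheral loop. By Lemma \ref{system} it preserves a disc system for $K_1$, so it has a fixed point.

Finally suppose that $\Gamma$ contains two elements that do not commute. Let $\Gamma_0$ be the group that they generate, and let $W$ be the compact subsurface filled by $\Gamma_0$. After an isotopy rel $K_1$, the map $h$ preserves $W$, and $\tilde h$ preserves the lift $\widetilde W$ that is invariant by $\Gamma_0$. The class of $h$ on $W$ fixes a filling family of loops, so it has finite order. Hence we may suppose that $h$ is an isometry of a hyperbolic structure on $W$. Then $\tilde h$ is an isometry of $\widetilde W$ that commutes with $\Gamma_0$, so it is the identity on $\widetilde W$.

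Let $D$ be a bounded complementary disc of $W$. It is invariant, so the points of $\Int(W)$ are not linked with $K_1\cap D$. Thus $\tilde h$ is not linked with $K_1\cap D$. But this non-empty $h$-invariant clopen set meets some $h$-minimal set $\gamma(K_0)$ with $\gamma\in G_1$, and so it contains it. This contradiction excludes the third case.
\end{proof}

\section{Localization in the convex hull}

If $\Lip(f-Id)\le1$, then
\begin{equation}\label{segment}
\text{no open segment $(x,f(x))$, with $f(x)\ne x$, contains a fixed point of $f$.}
\end{equation}
Indeed, if $z=x+t(f(x)-x)$ is fixed and $0<t<1$, then
\[ \|f(x)-x\|=\|(f-Id)(x)-(f-Id)(z)\|\le t\,\|f(x)-x\|. \]
If $f$ is also a homeomorphism, the maps $F_t=(1-t)Id+tf$ are injective for $0\le t\le1$, so $f$ preserves orientation. Thus the first part of Theorem \ref{hull} is a special case of the next result. The second part is proved in the appendix.

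\begin{theo}
Let $G$ be a nilpotent group generated by orientation-preserving homeomorphisms of $\RR$ that satisfy \eqref{segment}. If $\mathcal O$ is a bounded orbit, then $\Fix(G)$ meets $\overline{\mathcal O}\cup\Int(\Conv(\mathcal O))$.
\end{theo}

\begin{proof}
Put $K=\overline{\mathcal O}$ and $C=\Conv(K)$, so that $\Int(C)=\Int(\Conv(\mathcal O))$. Suppose that $\Fix(G)$ misses $K\cup\Int(C)$. If $\Int(C)\ne\emptyset$, choose $o\in\Int(C)$. Otherwise $C$ is a segment or a point. In that case, by \eqref{segment}, the intersection of $K$ with each component of $C-\Fix(G)$ is invariant, so $K$ lies in one component, and we choose $o\in K$. In both cases, for every $x\in K$ and every generator $f$, the triangle with vertices $o$, $x$, $f(x)$ misses $\Fix(G)$.

Let $U$ be the component of $\RR-\Fix(G)$ that contains $o$. It contains $K$, so it is invariant. Lifting the segments $[o,x]$ from a fixed point over $o$ gives a continuous section $s:K\to\widetilde U$. By \eqref{segment} the homotopy $F_t$ maps $U$ into $U$. Lift it starting at the identity, and let $\tilde f$ be its final map. The triangles show that $\tilde f\circ s=s\circ f$. Hence the lifts of elements of $G$ that preserve $s(K)$ form a lift of $G$. It has a compact invariant set and no global fixed point, contradicting Theorem \ref{main}.
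\end{proof}

\appendix
\section{An example}

We prove the second part of Theorem \ref{hull}. Identify $\RR$ with $\mathbb C$, and use polar coordinates $(r,\theta)$, with angles in radians. The periodic orbit will leave a neighborhood of the origin, describe a large loop in the convex sector $\Omega=\{r>0,\ 0\le\theta\le5\pi/6\}$, and be sent back by a strong contraction.

Let $P$ be the nearest point projection onto the closed sector $3\pi/4\le\theta\le3\pi/2$. It vanishes for $0\le\theta\le\pi/4$. Let $V$ be the interior of the part of the former sector where $r\le1$. Fix a compact set $J_0\subset V$ whose interior contains the arc $\{r=1/2,\ 4\pi/5\le\theta\le5\pi/6\}$ and the segment $I=\{-s-i/2\ ;\ 1/8\le s\le3/16\}$. There are a compact set $J\subset V$ and a constant $C$ such that any point of $J_0$ can be sent to any other by a $C$-Lipschitz homeomorphism supported in $J$.

\subsection*{The contraction}
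Let $\eta>0$ be small. Choose $R>1$ and a smooth non-increasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[R,\infty)$, with $r|\chi'(r)|\le\eta$. Put $b(u)=\max\{0,\frac14-|u+i/2|\}$. For $0\le\epsilon\le\eta$ define
\[ T_\epsilon(u)=u-(1-\epsilon)\chi(|u|)P(u)+\eta\,b(u). \]
Then $\Lip(T_\epsilon-Id)\le1+2\eta$, and $T_\epsilon=\epsilon\,Id+\eta b$ on $V$.

For $\epsilon>0$ the map $T_\epsilon$ is an orientation-preserving homeomorphism. Indeed, without the term $\eta b$ it preserves the four sectors bounded by $\theta=0,\pi/4,3\pi/4,3\pi/2$. In each of them it is the identity, or it changes a single polar or Cartesian coordinate in a strictly increasing way. On the support of $b$ it is $(u_1,u_2)\mapsto(\max\{u_1,\epsilon u_1\},\epsilon u_2)$. Since $b$ is non-decreasing in $u_1$ for $u_1\le0$, the first coordinate remains strictly increasing in $u_1$ after adding $\eta b$.

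\subsection*{The loop}
Choose smooth $2\pi$-periodic functions $\omega$ and $\alpha$ as follows. The function $\omega$ is positive on $[0,5\pi/6)$ and vanishes at $5\pi/6$. The function $\alpha$ equals $-1$ on $[\pi/4,5\pi/6]$, and it is so large on $[0,\pi/8]$ that
\[ \int_0^\theta\frac{\alpha}{\omega}>\log\frac{16R}{\eta}\qquad\text{for }\ \pi/4\le\theta\le4\pi/5. \]
Let $\Phi(r,\theta)=(re^{\kappa\alpha(\theta)},\theta+\kappa\omega(\theta))$. If $\kappa>0$ is small, then $e^\kappa<2$, $\Lip(\Phi-Id)\le\eta$, and the orbits of $\Phi$ follow closely the curves $d\log r=(\alpha/\omega)\,d\theta$.

The map $\Phi T_0$ has no fixed point in $\Omega$. For $\theta\le\pi/4$ it changes the angle. For $\theta\ge\pi/4$ it decreases the modulus, since $T_0$ maps the closed sector $\pi/4\le\theta\le5\pi/6$ into itself without increasing the modulus.

We have $T_0(I)=[\eta/16,\eta/8]$. For small $\kappa$, the $\Phi$-orbit of a point of this interval satisfies $r>R$ from the time when $\theta$ exceeds $\pi/4$ up to the first time $n$ when $\theta\ge4\pi/5$. So $T_0$ fixes all these points. The time $n$ does not depend on the initial point, and the modulus at time $n$ ranges over an interval $[m,2m]$ with $m>R$.

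From then on, $\Phi T_0$ keeps the angle in $[4\pi/5,5\pi/6)$ and acts on the modulus by $\rho(r)=e^{-\kappa}r(1-\chi(r))$. The successive $\rho$-preimages of $1/2$ are greater than $1$, tend to infinity, and have ratio $e^\kappa$ beyond $R$. So one of them lies in $[m,2m]$. We conclude that there is $w\in I$ whose iterates $x_1,\dots,x_N$ under $\Phi T_0$ lie in $\Int(\Omega)$, with $x_N\in\Int(J_0)$ and $x_j\notin J$ for $j<N$.

\subsection*{Closing the orbit}
For small $\epsilon>0$ the iterates $x_j^\epsilon$ of $w$ under $\Phi T_\epsilon$ have the same properties. Choose a $C$-Lipschitz homeomorphism $\psi$, supported in $J$, with $\psi(x_N^\epsilon)=w$, and put
\[ f=\Phi\circ T_\epsilon\circ\psi. \]
Then $\{x_1^\epsilon,\dots,x_N^\epsilon\}$ is a periodic orbit of $f$. Its convex hull lies in a compact subset $Q$ of $\Omega$ that does not depend on $\epsilon$. On $Q-J$ the map $f$ converges uniformly to $\Phi T_0$ as $\epsilon\to0$, so it has no fixed point there when $\epsilon$ is small. On $J$ we have $|f|\le4\eta$, which is less than the distance from $0$ to $J$ when $\eta$ is small. So the convex hull contains no fixed point.

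Finally, $T_\epsilon\psi-Id$ is locally $(1+2C\eta)$-Lipschitz on $V$ and locally $(1+2\eta)$-Lipschitz outside $J$. Since $C\ge1$ and $f-Id=(\Phi-Id)\circ T_\epsilon\psi+(T_\epsilon\psi-Id)$, we get
\[ \Lip(f-Id)\le\eta(2+2C\eta)+1+2C\eta. \]
This is less than $L$ when $\eta$ is small. \qed

\end{document}
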